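# Classicality of overconvergent Hilbert eigenforms of partial weight one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the small slope classicality theorem for overconvergent Hilbert eigenforms to weights with some components equal to one. At those embeddings no slope condition can be satisfied, and we replace it by the condition that the Galois representation is Hodge–Tate. The totally real field and the prime $p$ are arbitrary, and there is no hypothesis on the residual representation.

## 1. Introduction

Let $F$ be totally real of degree $d\ge2$ and let $p$ be any prime. Let $L\subset C=\mathbb C_p$ be a large finite extension of $\mathbb Q_p$, and put $\Sigma=\operatorname{Hom}(F,L)$. Each $\sigma\in\Sigma$ determines a prime $\mathfrak p(\sigma)\mid p$, with ramification index $e(\sigma)$. Fix a weight $(k,w)\in\mathbb Z^\Sigma\times\mathbb Z$ with $k_\sigma\ge1$ and $k_\sigma\equiv w \pmod 2$.

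An *eigenform* will mean an overconvergent cusp form $f$ of weight $(k,w)$ and tame level $K_1(\mathfrak n)$ which is an eigenvector for all Hecke operators and has nonzero $U_{\mathfrak p}$-eigenvalues $a_{\mathfrak p}$. We normalize $U_{\mathfrak p}$ so that ordinary forms have slope $0$.

Let $\rho_f:G_F\to\mathrm{GL}_2(L)$ be the Galois representation of $f$. Each $\sigma$ gives a map $G_L\to G_F$, hence a Sen operator on $\rho_f\otimes_LC$, whose eigenvalues are integers differing by $k_\sigma-1$. Call $\rho_f$ *$\sigma$-Hodge–Tate* if this operator is semisimple. This is automatic when $k_\sigma\ge2$. Call $\rho_f$ *strongly irreducible* if it is absolutely irreducible on every open subgroup. Among absolutely irreducible representations, this excludes only the induced ones and those with finite projective image.

### Previous results

Tian [Ti] proved classicality when $p$ is unramified with residue degrees $f_{\mathfrak p}\le2$ and $v_p(a_{\mathfrak p})<\min_{\sigma\mid\mathfrak p}k_\sigma-f_{\mathfrak p}$. Pilloni–Stroh [PS1] removed the condition on the degrees, and Bijakowski [Bi] allowed ramification. The best slope criterion is Breuil's bound
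$$v_p(a_{\mathfrak p(\sigma)})<(k_\sigma-1)/e(\sigma)\quad\text{for all }\sigma. \tag{1}$$
It was proved by Tian–Xiao [TX] for unramified $p$ and by Boxer–Pilloni [BP] for all $p$. The best Galois-theoretic criterion is due to Jiang [J1, J2]: an absolutely irreducible eigensystem in completed cohomology is classical if it is de Rham with *regular* weights.

None of these results applies if some $k_\sigma=1$. Then (1) asks for a negative slope, and the Hodge–Tate weights are not regular. Over $\mathbb Q$, Pan [Pa] proved that Hodge–Tate overconvergent eigenforms of weight one are classical. Over totally real fields, the gluing method of Buzzard–Taylor gives classicality in parallel weight one [Ka, PS2]. It needs several companion eigenforms, which are produced by modularity lifting under residual hypotheses.

### New results

**Theorem A.** *Let $f$ be an eigenform with $\rho_f$ strongly irreducible. Suppose that for every $\sigma\in\Sigma$ one of the following holds:*

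1. *$k_\sigma\ge2$ and $v_p(a_{\mathfrak p(\sigma)})<(k_\sigma-1)/e(\sigma)$;*
2. *$k_\sigma=1$ and $\rho_f$ is $\sigma$-Hodge–Tate.*

*Then $f$ is classical.*

If all $k_\sigma\geq 2$ this is the theorem of [BP]. The new content is that any set of weight one embeddings is allowed. For example, in Tian's setting ($F$ real quadratic, $p$ inert), an eigenform of weight $(k,1)$ with $\rho_f$ strongly irreducible and Hodge–Tate is classical as soon as $v_p(a_p)<k-1$.

Theorem A rests on a result for one embedding at a time, with no bound on the slope. The term *$\tau$-classical* is defined in §2; it is a version of Breuil's partial classicality (see [Hs]).

**Theorem B.** *Let $f$ be an eigenform with $k_\tau=1$, and exclude the case $d=2$, $k=(1,1)$. If $\rho_f$ is strongly irreducible and $\tau$-Hodge–Tate, then $f$ is $\tau$-classical.*

**Corollary C.** *Let $f$ be an eigenform of parallel weight one. If $\rho_f$ is absolutely irreducible and Hodge–Tate at all places above $p$, then it has finite projective image.*

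We do not prove converses, and we do not treat infinite slope or weights of mixed parity.

### Method and credits

We construct two maps $\mathrm{pr}_0,\mathrm{pr}_1$ out of a family of overconvergent cohomology groups. They detect different Sen weights. In weight $k$ they satisfy $\mathrm{pr}_1=\pm\partial\circ\mathrm{pr}_0$, where $\partial$ is the obstruction to $\tau$-classicality. If $\partial f\neq0$, two Sen eigenspaces must collide in weight $k$, and the Hodge–Tate condition then contradicts multiplicity one.

The principle that the Sen operator computes a Cousin map, and its use with multiplicity one, come from [Pa] and [BCGP]. Partial Sen operators on Hilbert modular varieties appear in Jiang–Pan [JP]. The map $\mathrm{pr}_0$ is an overconvergent Eichler–Shimura map in the sense of [AIS], and §4 adapts a vanishing argument of [BP].

## 2. Setting and quoted results

Let $G=\operatorname{Res}_{F/\mathbb Q}\mathrm{GL}_2$. Let $K_p$ be the Iwahori subgroup of matrices $\begin{pmatrix}a&b\\c&d\end{pmatrix}$ with $c\equiv0$ modulo each $\mathfrak p\mid p$. Choose a neat normal open subgroup $K^p$ of the tame level, with finite quotient $\Gamma$. Objects of level $K_1(\mathfrak n)$ are the $\Gamma$-invariants at level $K^p$.

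Let $Y$ be the Shimura variety of level $K^pK_p$, and $X$ a smooth projective $\Gamma$-equivariant toroidal compactification with boundary $D$. We view these as adic spaces over $C$ with an action of $G_L$. Let $\omega$ be the automorphic line bundle of weight $(k,w)$, and let $\nu:X_{\text{prokét}}\to X_{\rm an}$ be the projection. The cyclotomic character $\chi$ has Sen weight $1$.

The infinite level tower has a Hodge–Tate period map $z=(z_\sigma)$ to $(\mathbb P^1)^\Sigma$, on which $G$ acts by Möbius transformations. Choose coordinates so that the multiplicative ordinary locus lies over $\mathcal O_F\otimes\mathbb Z_p$. Then $U_{\mathfrak p}$ is the double coset of $\operatorname{diag}(\varpi_{\mathfrak p},1)$, for a uniformizer $\varpi_{\mathfrak p}$. Put $U_p=\prod U_{\mathfrak p}$ and $\varpi_\sigma=\sigma(\varpi_{\mathfrak p(\sigma)})$.

Radii $r\in p^{\mathbb Q}$ will satisfy $1<r<\min|\varpi_\sigma|^{-1}$. The following conditions are $K_p$-invariant, so they define subsets of $X$:
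$$X_I(r)=\{|z_\sigma|\le r\text{ for }\sigma\in I\},\qquad Z_I=\bigcap_rX_I(r),\qquad Z=Z_\Sigma .$$
The $X_I(r)$ are quasi-compact open and the $Z_I$ are closed. Cohomology on $Z_I$ is the colimit of cohomology on the $X_I(r)$. The sets $Z_I^\circ=Z_I\setminus\bigcup_{\sigma\notin I}Z_\sigma$ stratify $X$. We write $\mathcal G|_E$ for the restriction of a sheaf to a locally closed set $E$, extended by zero.

Let $\Omega$ be the preimage of the open polydisc of radii $|\varpi_\sigma|^{-1}$. Let $\Omega^{\sigma}\supset \Omega$ be defined by omitting the condition at $\sigma$. The correspondence $U_p$ sends $\Omega$ into $Z$ and $\Omega^\sigma$ into $Z_{\Sigma\setminus\sigma}$. Finite slope overconvergent forms extend canonically to $\Omega$. Call such a form **$\sigma$-classical** if it extends to $\Omega^\sigma$. This condition is stable under Hecke operators.

We use the following known results.

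**(Q1) Geometric Sen theory** [RC1, RC2]. Let $T_\sigma$ be the $\widehat{\mathcal O}$-line bundle pulled back from the $\sigma$-th tangent bundle of $(\mathbb P^1)^\Sigma$, and put $T_I=\bigotimes_{\sigma\in I}T_\sigma$. Then $\bigoplus T_\sigma\cong\Omega^1_X(\log D)\otimes\widehat{\mathcal O}(-1)$.

A relative locally analytic Banach $\widehat{\mathcal O}$-sheaf $\mathcal G$ has functorial commuting operators $\theta_\sigma:\mathcal G\to\mathcal G\otimes T_\sigma$. Its higher direct images on $X_{\text{két}}$ are the direct images of the cohomology sheaves of their Koszul complex. If $\mathcal G$ comes from a locally analytic Banach representation of the group of the tower, then $\theta_\sigma$ is, up to a nonzero constant, the action of the vector field $(t-z_\sigma)^2\partial_t$.

Let $e_\sigma\in H^1(X,T_\sigma^{-1})$ be half the class of the jet sequence of the $\sigma$-th tangent bundle. It is Galois invariant, and in the coordinate $z_\sigma$ it is represented by the cocycle $c\,dz/(cz+d)$. The vector field above acts nontrivially on this extension. So cup product with $e_I=\prod_{\sigma\in I}e_\sigma$ identifies $\nu_*T_I$ with the summand of $R^{|I|}\nu_*\widehat{\mathcal O}$ indexed by $I$.

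**(Q2) Affineness** [BP, §4]. The flag variety has a cover by affinoids whose rational subsets have affinoid preimage in the minimal compactification at all deep enough levels. For any automorphic line bundle $\omega'$, the sheaf $\omega'(-D)$ has no higher direct images on the minimal compactification.

**(Q3) Higher Coleman theory** [BP, §§1.2–1.3].

1. A finite slope form that is $\sigma$-classical for all $\sigma$ is classical.
2. An eigenform with $v_p(a_{\mathfrak p(\sigma)})<(k_\sigma-1)/e(\sigma)$ is $\sigma$-classical.

In the language of [BP], $\Omega$ and the $\Omega^\sigma$ lie over the tubes of the Schubert varieties of dimensions $0$ and $1$. The obstructions to extension are the components of the first differential of the Cousin spectral sequence. Statement 1 follows from the vanishing of $H^i_w$ for $i<\ell(w)$. Statement 2 follows from the slope bound on the interior part of $H^1_w$, for $w$ the reflection at $\sigma$.

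**(Q4) Multiplicity one.** Let $\mathfrak m$ be the maximal ideal of $f$ in the full Hecke algebra, and $S$ the generalized $\mathfrak m$-eigenspace of overconvergent cusp forms over $C$. It has finite dimension $\mu$. By the $q$-expansion principle, $S[\mathfrak m]=Cf$.

Standard facts about families are recalled in §7. Until the proof of Theorem B is complete, fix $\tau$ with $k_\tau=1$ and put $J=\Sigma\setminus\{\tau\}$.

## 3. Coefficient sheaves

Put $n_\sigma=k_\sigma-2$, so that $n_\tau=-1$. Put $\Lambda=L[[s_\sigma:\sigma\in\Sigma]]$. The letter $N$ denotes a $\Lambda$-module of finite length.

Let $\mathcal L$ be the equivariant line bundle of multidegree $(n_\sigma)$ on $(\mathbb P^1)^\Sigma$ such that $z^*\mathcal L\otimes T_\Sigma$ is a Tate twist of $\omega\otimes\widehat{\mathcal O}$. In affine coordinates $t=(t_\sigma)$, its automorphy factor $\kappa_0(\gamma,t)$ is $\prod(c_\sigma t_\sigma+d_\sigma)^{n_\sigma}$ times an algebraic character of $\det\gamma$. Put
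$$\kappa(\gamma,t)=\kappa_0(\gamma,t)\prod_\sigma\exp\bigl(-\tfrac12s_\sigma\log\gamma_\sigma'(t_\sigma)\bigr),\qquad \gamma'(t)=\frac{\det\gamma}{(ct+d)^2}. \tag{2}$$

Let $A_N^r$ be the space of $N$-valued analytic functions on the polydisc $|t_\sigma|\le r$, with $K_p$-action $\gamma^*\phi(t)=\kappa(\gamma,t)\phi(\gamma t)$. The centre acts through a power of the norm, so this defines a local system. We let $\operatorname{diag}(\varpi_{\mathfrak p},1)$ act by substitution alone; this gives the normalized $U_{\mathfrak p}$. Set
$$A_N=\varinjlim_{r\to1}A_N^r,\qquad \mathcal A_N=\varinjlim_{r\to1}A_N^r\widehat\otimes\widehat{\mathcal O}.$$

The divisors $\Delta_\sigma=\{t_\sigma=z_\sigma\}$ are $K_p$-invariant. Define
$$\mathcal B_N=\mathcal A_N\Big/\sum_{\sigma\in J}\mathcal A_N(-\Delta_\sigma),\qquad \mathcal C_N=\mathcal B_N/\mathcal B_N(-\Delta_\tau).$$
Thus $\mathcal B_N$ is supported on $Z_J$ and consists of functions of $t_\tau$, while $\mathcal C_N$ is supported on $Z$. They are colimits of Banach sheaves on $X_J(r)$ and $X_\Sigma(r)$. The monomial bases show that (Q1) applies to these.

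### The operators $\theta_\sigma$

By (2),
$$\theta_\sigma=(t_\sigma-z_\sigma)^2\partial_{t_\sigma}-(n_\sigma+s_\sigma)(t_\sigma-z_\sigma).$$
We compute on germs at a point $x\in Z_I^\circ$, that is, in the colimit over neighbourhoods of $x$ and over $r\to1$. We drop the index $\sigma$.

*If $\sigma\in I$*, we may assume $|z|\le r$ and expand in $u=t-z$. Then
$$\theta u^m=(m-n-s)u^{m+1}. \tag{3}$$

*If $\sigma\notin I$*, we may assume $|z|\ge r_0>r$. Then $v=(1-t/z)^{n+s}$ is a unit, and
$$\theta(v\phi)=(t-z)^2v\,\partial_t\phi . \tag{4}$$

The norms of $1/m$, and of $(m-n-s)^{-1}$ on $N$ for $m\ne n$, grow polynomially in $m$. So termwise division converges after shrinking $r$. This splits each one-variable complex into its cohomology and a contractible part. The splittings in different variables commute. Hence the Koszul cohomology is the tensor product of the one-variable cohomologies read off from (3) and (4).

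In the cases used below these are germs of vector bundles with trivial Sen operator. They have no higher Kummer étale cohomology on affinoids, so (Q1) computes $R^q\nu_*$.

In particular, $\ker(\theta_\tau|\mathcal B_N)$ has zero germs on $Z$ and is generated by $v$ on $Z_J\setminus Z$. Put
$$\mathcal F_N=\nu_*(\mathcal C_N\otimes T_\Sigma),\qquad \mathcal E_N=\nu_*\bigl(\ker(\theta_\tau|\mathcal B_N)\otimes T_J\bigr).$$

**Lemma 3.1.** *There is $\xi=\xi_0-\frac12\sum s_\sigma$, with $\xi_0\in\mathbb Z$, with the following property. For each Artinian quotient $R$ of $\Lambda$ there are invertible $\mathcal O\otimes R$-modules $\mathcal M_0$ on $X_\Sigma(r)$ and $\mathcal M_1$ on $X_J(r)\setminus Z_\tau$, defined over $L$, such that for finite $R$-modules $N$*
$$\mathcal F_N=(\mathcal M_0\otimes_RN)(\chi^{\xi})|_Z,\qquad \mathcal E_N=(\mathcal M_1\otimes_RN)(\chi^{\xi+s_\tau})|_{Z_J\setminus Z}.$$
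*For $R=L$, both $\mathcal M_0$ and $\mathcal M_1$ are restrictions of $\omega$.*

*Proof.* Let $y$ be $z_\sigma$ or $1/z_\sigma$, on the region where it is the coordinate in use. For $\zeta\in\mathfrak m_R$, let $T_\sigma^\zeta$ be the invertible $\widehat{\mathcal O}\otimes R$-module with a Galois-invariant basis on the tower and $K_p$-cocycle $\exp(-\zeta\log\gamma'(y))$. By (2), near $Z$,
$$\mathcal C_R\otimes T_\Sigma=z^*\mathcal L\otimes T_\Sigma\otimes\bigotimes_\sigma T_\sigma^{s_\sigma/2}.$$
We have the identity
$$(1-\gamma t/\gamma z)(ct+d)=(1-t/z)\,\frac{\det\gamma}{a+b/z}.$$
Since $n_\tau=-1$, it shows that $\ker\theta_\tau\otimes T_J$ has the same description, with $T_\tau^{s_\tau/2}$ replaced by $T_\tau^{-s_\tau/2}$ in the coordinate $1/z_\tau$. It therefore suffices to find, locally on $X$, a $K_p$-invariant generator of $T_\sigma^\zeta$ on which $G_L$ acts by $\chi^{-\zeta}$. The transition functions between such generators are Galois invariant, hence defined over $L$.

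Work over a small affinoid $V$ defined over $L$. By (Q1), $\partial_y=h\,\epsilon$, where $h$ is a unit on the tower and $\epsilon$ is $K_p$-invariant with Galois character $\chi^{-1}$. Thus $\gamma^*h=h/\gamma'(y)$ and $gh=\chi(g)h$.

Some power $h^m$ is then invariant modulo $1+p\widehat{\mathcal O}^+$. Since $\widehat{\mathcal O}^\times/(1+p\widehat{\mathcal O}^+)=\mathcal O^\times/(1+p\mathcal O^+)$, its class is represented Kummer étale locally on $V$ by a unit $h_0$. The functions $m^{-1}\log(h^m/h_0)$ differ by sections of $\mathcal O$. As $H^1_{\text{két}}(V,\mathcal O)=0$, they can be corrected to one function $\ell$ with
$$\gamma^*\ell=\ell-\log\gamma'(y),\qquad g\ell=\ell+\log\chi(g).$$
Multiplying the basis of $T_\sigma^\zeta$ by $\exp(-\zeta\ell)$ gives the required generator. ∎

By the lemma and (Q1), cup product with $e_\Sigma$ identifies $\mathcal F_N$ with $R^d\nu_*\mathcal C_N$. Put $\Phi_0(N)=H^0(X,\mathcal F_N)$. We obtain a natural Galois-equivariant map
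$$\mathrm{pr}_0:H^d(X,\mathcal A_N)\to H^d(X,\mathcal B_N)\to H^0(X,R^d\nu_*\mathcal C_N)=\Phi_0(N).$$

**Lemma 3.2.**

1. *On $Z_I^\circ$, the sheaf $R^q\nu_*\mathcal A_L$ vanishes for $q>|I|$, and in general is a finite direct sum of restrictions of automorphic line bundles. The map $R^d\nu_*\mathcal A_L\to\mathcal F_L$ is the projection onto one summand.*
2. *We have $R^d\nu_*\mathcal B_N=\mathcal F_N$. Cup product with $e_J$ embeds $\mathcal E_N$ as a direct summand of $R^{d-1}\nu_*\mathcal B_N$, with complement the subsheaf of sections supported on $Z$.*

*Proof.* (1) Put $s=0$. For $\sigma\notin I$, the operator $\theta_\sigma$ is surjective, with kernel spanned by $(t-z)^n$.

For $\sigma\in I$ and $n=-1$, it is injective, with cokernel spanned by $1$. For $\sigma\in I$ and $n\ge0$, its kernel is spanned by $u^n$ and its cokernel by $1$ and $u^{n+1}$. These last two lines are $K_p$-stable. They are the images of the polynomials of degree at most $n$ and of the multiples of $u^{n+1}$.

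Each of these lines is pulled back from a $\mathrm{GL}_2$-equivariant line bundle on $\mathbb P^1$. Their products over $\sigma$ have the central character of $\mathcal L$, so they give automorphic line bundles. The map to $\mathcal F_L$ retains the summand spanned by $1$.

(2) On $\mathcal B_N$ we have $\theta_\sigma=0$ for $\sigma\in J$. At points of $Z$, the operator $\theta_\tau$ is injective with cokernel $\mathcal C_N\otimes T_\tau$, because $m+1-s_\tau$ is invertible for all $m\geq0$. Elsewhere it is surjective. So the Koszul cohomology is $\mathcal C_N\otimes T_\Sigma$ in degree $d$, and in degree $d-1$ it is
$$(\ker\theta_\tau\otimes T_J)\oplus\bigoplus_{\sigma\in J}\mathcal C_N\otimes T_{\Sigma\setminus\sigma}.$$
Functoriality for $\ker\theta_\tau\subset\mathcal B_N$ identifies the first summand with the image of cup product with $e_J$. ∎

## 4. Every cusp form is in the image of $\mathrm{pr}_0$

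**Lemma 4.1.** *For any automorphic line bundle $\omega'$, we have $H^i(X,\omega'(-D)|_{Z_I^\circ})=0$ for $i>d-|I|$.*

*Proof.* We first prove the same bound for $H^i(X_I(r),\omega'(-D))$. Let $\mathcal S$ be the colimit of the sheaves of cusp forms on the tower of minimal compactifications. It is $G(\mathbb Q_p)$-equivariant. By (Q2), the group in question is the space of $K_p$-invariants in the cohomology of $\mathcal S$ on $z^{-1}(B_r^I\times\mathbf P)$. Here $B_r$ is the disc of radius $r$ and $\mathbf P=(\mathbb P^1)^{\Sigma\setminus I}$.

Translation by $\operatorname{diag}(p^m,1)$ replaces $r$ by an arbitrarily small $\varepsilon$. For small $\varepsilon$, quasi-compactness gives a finite affinoid cover of $\mathbf P$ by sets $V$ such that $B_\varepsilon^I\times V$ is rational in a member of the cover in (Q2). The same then holds for rational subsets of $V$. So $\mathcal S$ has no higher direct images along $z^{-1}(B_\varepsilon^I\times\mathbf P)\to\mathbf P$. The spectral space $\mathbf P$ has dimension $d-|I|$, hence cohomological dimension at most $d-|I|$. This proves the bound on $X_I(r)$, and so on $Z_I$.

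For any sheaf $\mathcal G$ there is a resolution
$$0\to\mathcal G|_{Z_I^\circ}\to\mathcal G|_{Z_I}\to\bigoplus_{I'\supset I,\ |I'|=|I|+1}\mathcal G|_{Z_{I'}}\to\cdots ,$$
as one checks on stalks. The lemma follows. ∎

**Proposition 4.2.** *For every $j\ge1$, the image of*
$$H^d(X,\mathcal A_{\Lambda/\mathfrak m_\Lambda^j})\to H^d(X,\mathcal A_L)\xrightarrow{\mathrm{pr}_0}\Phi_0(L)=H^0(Z,\omega)$$
*contains $H^0(Z,\omega(-D))$.*

*Proof.* Let $\mathcal N$ be the mapping fibre of $R\nu_*\mathcal A_L(-D)\to\mathcal F_L(-D)[-d]$. By Lemma 3.2(1), its $q$-th cohomology sheaf has a finite filtration with pieces $\omega'(-D)|_{Z_I^\circ}$, where $|I|\ge q$. Lemma 4.1 gives $H^i(X,\mathcal N)=0$ for $i>d$. Hence $H^d(X,\mathcal A_L(-D))$ surjects onto $H^0(Z,\omega(-D))$.

The same argument gives $H^{d+1}(X,\mathcal A_L(-D))=0$. By dévissage, every class in $H^d(X,\mathcal A_L(-D))$ lifts to $H^d(X,\mathcal A_{\Lambda/\mathfrak m_\Lambda^j}(-D))$. Now apply $\mathcal O(-D)\to\mathcal O$. ∎

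## 5. The second map

Let $X'(r)$ be the union of the connected components of $X_J(r)$ that meet $Z$. Put
$$Z'=\bigcap_rX'(r),\qquad \Phi_1(N)=H^1(Z',\mathcal E_N).$$
For $N=L$, up to a Tate twist, we have the exact sequence
$$0\to\mathcal E_L\to\omega|_{Z_J}\to\omega|_Z\to0. \tag{5}$$
Let $\partial:\Phi_0(L)\to\Phi_1(L)$ be its connecting map on $Z'$.

**Proposition 5.1.**

1. *The functors $\Phi_0$ and $\Phi_1$ are left exact.*
2. *If $g\in S$ and $\partial g=0$, then $U_pg$ is $\tau$-classical.*
3. *There is a natural Galois-equivariant $C$-linear map $\mathrm{pr}_1:H^d(X,\mathcal A_N)\to\Phi_1(N)$, which for $N=L$ equals $\pm\partial\circ\mathrm{pr}_0$.*

*Proof.* (1) By Lemma 3.1, $\mathcal E_N$ and $\mathcal F_N$ are exact in $N$. It suffices to show that $H^0(Z',\mathcal E_N)=0$. The support of a section is closed and misses $Z$. It is also open in $Z'$, by the identity theorem on the smooth space $X$. An open and closed subset of $Z'$ comes from one of some $X'(r)$. That subset misses $Z$, so it is empty.

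(2) If $\partial g=0$, then $g$ extends to some $X'(r)$. Extend it by zero on the other components of $X_J(r)$. Applying $U_p$ gives a section on $\Omega^\tau$ whose restriction to $\Omega$ is $U_pg$.

(3) Consider the residue sequence
$$0\to\mathcal B_N\otimes T_J\to\mathcal B_N(\Delta_\tau)\otimes T_J\to\mathcal C_N\otimes T_\Sigma\to0. \tag{6}$$
Its connecting map, followed by cup product with $e_J$, defines
$$\delta:\Phi_0(N)\to H^d(X,\mathcal B_N).$$

To compute $\mathrm{pr}_0\circ\delta$, push out (6) along $\mathcal B_N\to\mathcal C_N$. Dropping the index $\tau$, the splitting $1/(t-z)$ is sent by $\gamma$ to $\kappa(\gamma,t)/(\gamma t-\gamma z)$. Since $n_\tau+1=0$, this equals, up to a factor independent of $t$,
$$\frac1{t-z}\Bigl(\frac{ct+d}{cz+d}\Bigr)^{s_\tau}\equiv\frac1{t-z}+s_\tau\frac c{cz+d}\pmod{t-z}.$$
So the pushout has class $\pm s_\tau e_\tau$. Choose the sign of $\delta$ so that $\mathrm{pr}_0\circ\delta=s_\tau$.

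By Lemma 3.2(2), the kernel of $\mathrm{pr}_0$ on $H^d(X,\mathcal B_N)$ is the first step of the Leray filtration. It therefore has a natural map
$$\lambda:\ker\mathrm{pr}_0\to H^1(X,R^{d-1}\nu_*\mathcal B_N)\to H^1(Z',\mathcal E_N).$$
For $c\in H^d(X,\mathcal A_N)$ with image $c'\in H^d(X,\mathcal B_N)$, define
$$\mathrm{pr}_1(c)=\lambda\bigl(\delta(\mathrm{pr}_0c)-s_\tau c'\bigr).$$
All these maps are natural in $N$ and Galois equivariant.

Now take $N=L$. The bundle $\mathcal L(\Delta_\tau)$ has degree zero in $t_\tau$. Its sections along the whole projective $t_\tau$-line give a map $\omega|_{Z_J}\to\nu_*(\mathcal B_L(\Delta_\tau)\otimes T_J)$. In coordinates, this is multiplication by $1/(t_\tau-z_\tau)$. It defines a morphism from (5) to (6).

Hence $\delta(g)$ is, up to sign, the cup product of $e_J$ with the connecting class of $g$ in (5). Lemma 3.2(2) gives $\lambda\delta=\pm\partial$. Since $s_\tau=0$ on $L$, the formula follows. ∎

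## 6. Galois weights

The group $\Phi_1(R)$ need not be Hausdorff, so we take some care.

**Proposition 6.1.** *Let $R$ be an Artinian quotient of $\Lambda$ and $\zeta\in\mathbb Z+\mathfrak m_R$. Suppose that an open subgroup $H\subset G_L$ acts on $y\in\Phi_i(R)$ by $\chi^\zeta$. Then $y$ is killed by $\zeta-\xi$ if $i=0$, and by $(\zeta-\xi-s_\tau)^2$ if $i=1$.*

*Proof.* Let $B$ be an $L$-Banach $R$-module with trivial Galois action, and let $\zeta'\in\mathbb Z+\mathfrak m_R$. Tate's normalized traces [Ta, §3] show that
$$\zeta'\text{ kills }H^q(H,B\widehat\otimes C(\chi^{-\zeta'}))\quad\text{for }q=0,1. \tag{7}$$
Indeed, there is nothing to prove about the weight zero part unless $\zeta'$ is nilpotent; otherwise the groups vanish by dévissage. If $\zeta'$ is nilpotent, the traces reduce them to the kernel and cokernel of $\chi(g)^{-\zeta'}-1$ for a suitable $g$, and this element is $\zeta'$ times a unit. With Lemma 3.1, (7) proves the case $i=0$.

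For $i=1$, put $\zeta'=\zeta-\xi-s_\tau$ and
$$V_r=X'(r)\cap\{|z_\tau|\ge r\},\qquad V_r^0=X'(r)\cap\{|z_\tau|=r\}.$$
The sheaf $\mathcal E_R$ vanishes on $Z$. By excision, and after untwisting, $\Phi_1(R)$ is therefore the colimit of the relative cohomology groups $H^1(V_r,V_r^0;\mathcal M_1)$. Each of these is computed by $K_r^\bullet\widehat\otimes_LC$, where $K_r^\bullet$ is a shifted cone of Čech complexes of separable $L$-Banach spaces.

Represent $y$ by cocycles $y_r$ with compatible classes. Let $H_r$ be the subgroup of those $g\in H$ for which $\chi(g)^{-\zeta'}gy_r-y_r$ is a coboundary. Put $B_r=K_r^0/\ker d$. The coboundaries are the image of a continuous injection of the Polish space $B_r\widehat\otimes C$, so $H_r$ is Borel. Countably many $H_r$ cover $H$. By the theorems of Baire and Pettis, one of them is open [Ke, §§9, 15].

On this $H_r$, the map $g\mapsto\chi(g)^{-\zeta'}gy_r-y_r$ is a cocycle with values in $B_r\widehat\otimes C(\chi^{-\zeta'})$, and it has closed graph. The closed graph theorem for Polish groups, applied to the associated homomorphism into the semidirect product, shows that it is continuous. By (7) with $q=1$, the cocycle $\zeta'y_r$ is cohomologous to one on which $H_r$ acts by $\chi^{\zeta'}$. By (7) with $q=0$, that cocycle is killed by $\zeta'$. ∎

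## 7. The Hecke module

### Families

We recall the standard theory of finite slope families; see [Han], [AIP] and [BP, §6]. Fix $h$ at least the $U_p$-slope of $f$. On a small closed polydisc $W$ around $s=0$, formula (2) defines a coefficient module $A_W$. After shrinking $W$ we have:

* a perfect complex $\mathbf C_W=R\Gamma(Y,A_W)^{\Gamma,\le h}$ of $\mathcal O(W)$-modules, compatible with base change, whose cohomology has commuting Hecke and continuous Galois actions;
* a finite projective Hecke module $S_W$, whose fibre at $s$ is the space of overconvergent cusp forms of weight $(k+s,w)$ and slope $\le h$.

Consider the integral points $s$ with sufficiently large and divisible coordinates, with $k+s$ not parallel, and at which $H^*(\mathbf C_W)$ is locally free. They are Zariski dense. At these points the control theorems identify both fibres with classical spaces. The cohomology is cuspidal because the weight is not parallel [Har].

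There $H^d(\mathbf C_W)_s\cong S_{W,s}^{\oplus2^d}$ as Hecke modules. As a Galois module it is a direct sum of $2^d$-dimensional representations, each with the trace of the tensor induction of some $\rho_\pi$ [BL]. Depending on conventions, one must dualize $\rho_\pi$ and make a fixed Tate twist. Neither affects our statements, and we suppress them.

Put $M_0=H^d(\mathbf C_W\otimes\Lambda)_{\mathfrak m}$. Let $M=M_0^{**}$ be its reflexive hull over $\Lambda$. By density, the characteristic polynomial of any Hecke operator on the generic fibre of $H^d(\mathbf C_W)$ is the $2^d$-th power of that on $S_W$. Choosing an operator that separates the eigensystems at $s=0$, we get
$$\operatorname{rank}_\Lambda M=2^d\mu. \tag{8}$$

Let $\mathbf T\subset\operatorname{End}_\Lambda(M)$ be the local $\Lambda$-algebra generated by the Hecke operators away from $\mathfrak np$. The traces of the $\rho_\pi$ interpolate to a pseudocharacter. As $\rho_f$ is absolutely irreducible, this is the trace of a lift $\rho:G_F\to\mathrm{GL}_2(\mathbf T)$ of $\rho_f$.

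Let $\widetilde F$ be the Galois closure of $F$, and $\rho^\sigma$ the conjugate representation of $G_{\widetilde F}\supset G_L$ indexed by $\sigma$. By Sen theory in families [Se] and density, its Sen operator $\Theta_\sigma\in M_2(\mathbf T\widehat\otimes C)$ has characteristic polynomial with roots
$$\alpha_\sigma=w_0-\tfrac12(k_\sigma-1+s_\sigma),\qquad \beta_\sigma=w_0+\tfrac12(k_\sigma-1+s_\sigma), \tag{9}$$
where $w_0$ is a constant.

**Proposition 7.1.** *Under the hypotheses of Theorem B, the action of $G_{\widetilde F}$ on $M$ comes from an action of $\bigotimes_\sigma\operatorname{End}_{\mathbf T}(\rho^\sigma)$ that commutes with all Hecke operators.*

*Proof.* Put $\mathbf V=\bigotimes_\sigma\rho^\sigma$. Let $\mathfrak q\subset\Lambda$ be a prime of height at most one, and $\mathfrak Q$ a prime of $\mathbf T$ above it. We claim that $\mathbf V$ is absolutely irreducible over the residue field of $\mathfrak Q$.

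The representation $\rho\bmod\mathfrak Q$ specializes to $\rho_f$, so it is strongly irreducible. Thus each $\rho^\sigma\bmod\mathfrak Q$ has Zariski dense image in $\mathrm{PGL}_2$. If their adjoint representations $\operatorname{ad}^0$ are pairwise nonisomorphic, the Goursat–Ribet lemma shows that the joint image is dense in $\mathrm{PGL}_2^\Sigma$. The claim follows in that case.

Suppose instead that the adjoints for $\sigma\ne\sigma'$ are isomorphic. They have equal traces and are residually absolutely irreducible, so they are isomorphic over $\mathbf T/\mathfrak Q$ by Carayol's lemma. By (9),
$$(k_\sigma-1+s_\sigma)^2\equiv(k_{\sigma'}-1+s_{\sigma'})^2\pmod{\mathfrak q}.$$
Hence $k_\sigma=k_{\sigma'}$ and $\mathfrak q=(s_\sigma\pm s_{\sigma'})$. So $\{\sigma,\sigma'\}$ is the only such pair. The set of such pairs is stable under $G_{\mathbb Q}$, which acts transitively on $\Sigma$. This forces $d=2$ and $k=(1,1)$, which is excluded. The claim is proved.

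Let $\mathcal R$ be the Cayley–Hamilton quotient of $\mathbf T[G_{\widetilde F}]$ for the pseudocharacter $\operatorname{tr}\mathbf V$. The Cayley–Hamilton identities hold at the dense set of classical points above, so $\mathcal R$ acts on $M$.

A Cayley–Hamilton algebra of dimension $m$ is Azumaya of rank $m^2$ over its absolutely irreducible locus [Ch, Theorem 2.22 and Corollary 2.23]. The map $\mathcal R_{\mathfrak q}\to\operatorname{End}_{\mathbf T}(\mathbf V)_{\mathfrak q}$ is surjective by Burnside's theorem and Nakayama's lemma. It is therefore an isomorphism.

So $\operatorname{End}_{\mathbf T}(\mathbf V)$ acts on $M\otimes\operatorname{Frac}\Lambda$, commutes with the Hecke operators, and preserves $M_{\mathfrak q}$ for every $\mathfrak q$ of height one. Since $M$ is reflexive, it is the intersection of these localizations. ∎

### The two maps on $M$

For a finite $\Lambda$-module $E$, put $\widehat\Phi_i(E)=\varprojlim_j\Phi_i(E/\mathfrak m_\Lambda^jE)$. This functor is left exact, by Proposition 5.1(1) and the Artin–Rees lemma. In particular, $\widehat\Phi_i(\Lambda/\mathfrak q)$ is torsion-free over $\Lambda/\mathfrak q$ for every prime $\mathfrak q$. Dualizing a finite presentation of $E$ also gives
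$$\operatorname{Hom}_\Lambda(E,\widehat\Phi_i(\Lambda))=\widehat\Phi_i(E^*).$$

The maps $\mathrm{pr}_i$ induce maps $M_0\to\widehat\Phi_i(\Lambda)$. Since $M_0^*=M^*$, they extend uniquely to
$$\mathrm{pr}_i:M\to\widehat\Phi_i(\Lambda).$$
Uniqueness shows that the extensions are Galois equivariant. The map $\mathrm{pr}_0$ is also Hecke equivariant. For $M_0$ this can be checked over $Y$, where the correspondences are finite étale and the construction is equivariant. It then follows for $M$ by uniqueness.

Proposition 5.1(3) gives the relation $\mathrm{pr}_1=\pm\partial\circ\mathrm{pr}_0$ at $s=0$ on classes from $M_0$. We also need it on $M$.

**Proposition 7.2.** *The reductions $\overline{\mathrm{pr}}_i:M\to\Phi_i(L)$ satisfy $\overline{\mathrm{pr}}_1=\pm\partial\circ\overline{\mathrm{pr}}_0$. The $C$-span of $\overline{\mathrm{pr}}_0(M)$ contains $S$.*

*Proof.* Take $\tau_{\ge d-1}R\nu_*\mathcal B_N$, and divide by the complement of $\mathcal E_N$ in its $(d-1)$-st cohomology sheaf given by Lemma 3.2(2). Using functorial resolutions, we obtain a complex $\mathcal K_N$, $\Lambda$-linear and functorial in $N$. Its only cohomology sheaves are $\mathcal E_N$ in degree $d-1$ and $\mathcal F_N$ in degree $d$. Put $\Psi(N)=H^d(Z',\mathcal K_N)$. There is an exact sequence
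$$0\to\Phi_1(N)\to\Psi(N)\to\Phi_0(N).$$

Both cohomology sheaves are exact in $N$, and $H^{d-1}(Z',\mathcal K_N)=H^0(Z',\mathcal E_N)=0$. So $\Psi$ is left exact. The definitions of $\mathrm{pr}_0$ and $\mathrm{pr}_1=\delta\circ\mathrm{pr}_0-s_\tau$ make sense on $\Psi(N)$, and the original maps factor through these. On all of $\Psi(L)$ we have $\mathrm{pr}_1=\pm\partial\circ\mathrm{pr}_0$, because $\lambda\delta=\pm\partial$.

By left exactness, $M_0\to\widehat\Psi(\Lambda)$ extends to $M$ as above. By uniqueness, this extension induces both $\mathrm{pr}_i$. This proves the first assertion.

For the second, the unit ball of $A_N^r$ modulo $p^m$ is a union of finite $K_p$-modules. The primitive comparison theorem and purity [DLLZ, §§4.6, 6.2] therefore identify $H^d(X,A_N^r\widehat\otimes\widehat{\mathcal O})$ with $H^d(Y,A_N^r\widehat\otimes C)$.

Given $g\in S$, lift it by Proposition 4.2 to the coefficients $\Lambda/\mathfrak m_\Lambda^j$. Average the lift over $\Gamma$ and project it to the $\mathfrak m$-component of the slope $\le h$ part. Equivariance shows that its image is still $g$. For large $j$, the image of $H^d(\mathbf C_W\otimes\Lambda/\mathfrak m_\Lambda^j)_{\mathfrak m}$ in $H^d(\mathbf C_W\otimes L)_{\mathfrak m}$ equals the image of $M_0$, by the Mittag-Leffler property. ∎

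## 8. Proofs of the theorems

### Proof of Theorem B

**Step 1: restriction to a line.** Choose $\Lambda\to\Lambda_1=L[[s]]$, $s_\sigma\mapsto c_\sigma s$, such that $M$ is free at the generic point of this line and the $2^d$ sums $\sum\pm c_\sigma$ are distinct. In particular $c_\sigma\neq0$. Put
$$P_1=(M\otimes_\Lambda\Lambda_1)/\text{torsion},\qquad P=P_1\otimes_{\Lambda_1}C[[s]].$$
The modules $\widehat\Phi_i(\Lambda_1)$ are torsion-free, so we get $C[[s]]$-linear maps $\mathrm{pr}_i:P\to\widehat\Phi_i(\Lambda_1)$.

By Proposition 7.1, the $\Theta_\sigma$ act on $P$ and commute, and their sum is the Sen operator. For $I\subset\Sigma$, let $P^I\subset P[1/s]$ be the subspace where $\Theta_\sigma=\alpha_\sigma$ for $\sigma\in I$ and $\Theta_\sigma=\beta_\sigma$ for $\sigma\notin I$.

The projector onto $P^I$ is a tensor product of rank one idempotents in $2\times2$ matrix algebras. So (8) gives $\dim P^I=\mu$. The Sen operator acts on $P^I$ by
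$$\xi_I=\sum_{\sigma\in I}\alpha_\sigma+\sum_{\sigma\notin I}\beta_\sigma .$$
These $2^d$ elements have distinct linear terms.

**Step 2: each map detects one eigenspace.** The module $\varprojlim_jD_{\rm Sen}(P_1/s^j)$ spans $P$. It is stable under the $\Theta_\sigma$, since they commute with $G_L$. Apply to it the operator
$$\prod_{\sigma\in I}(\Theta_\sigma-\beta_\sigma)\prod_{\sigma\notin I}(\Theta_\sigma-\alpha_\sigma).$$
We get vectors spanning $P^I$. Modulo each $s^j$, each of them is a $\chi^{\xi_I}$-eigenvector for an open subgroup of $G_L$.

By Proposition 6.1 and torsion-freeness, $\mathrm{pr}_0$ kills $P\cap P^I$ unless $\xi_I=\xi$. Likewise $\mathrm{pr}_1$ kills it unless $\xi_I=\xi+s_\tau$. Proposition 7.2 shows that $\mathrm{pr}_0\ne0$. Comparing linear terms gives $\xi=\xi_\Sigma$. Since $\beta_\tau-\alpha_\tau=s_\tau$, we also get $\xi+s_\tau=\xi_J$.

Thus both maps factor through
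$$Q=P\Big/\ker\prod_{\sigma\in J}(\Theta_\sigma-\beta_\sigma).$$
This is a free $C[[s]]$-module of rank $2\mu$, with commuting actions of the Hecke operators and $\operatorname{End}_{\mathbf T}(\rho^\tau)$. Let $Q^\alpha$ and $Q^\beta$ be the kernels of $\Theta_\tau-\alpha_\tau$ and $\Theta_\tau-\beta_\tau$. They are saturated of rank $\mu$, and
$$\mathrm{pr}_0(Q^\beta)=0,\qquad\mathrm{pr}_1(Q^\alpha)=0.$$

Write a bar for reduction modulo $s$. The image of $\overline{\mathrm{pr}}_0$ contains $S$ and has dimension at most $\mu$. Hence we have an isomorphism of Hecke modules
$$\overline{\mathrm{pr}}_0:\overline Q/\overline{Q^\beta}\xrightarrow{\ \sim\ }S. \tag{10}$$

**Step 3: $\partial$ is not injective on $S$.** Suppose it is. By Proposition 7.2 and (10),
$$\overline{Q^\alpha}\subset\ker\overline{\mathrm{pr}}_1=\ker\overline{\mathrm{pr}}_0=\overline{Q^\beta}.$$
The dimensions agree, so $\overline{Q^\alpha}=\overline{Q^\beta}$.

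Put $\mathsf N=\beta_\tau-\Theta_\tau$. It maps $Q$ into $Q^\alpha$, kills $Q^\beta$, and acts on $Q^\alpha$ by $c_\tau s$. Any $y\in Q^\alpha$ can now be written $y=y'+sy''$ with $y'\in Q^\beta$ and $y''\in Q$. Applying $\mathsf N$ and dividing by $s$ gives $c_\tau y=\mathsf Ny''$. Hence $\mathsf NQ=Q^\alpha$.

It follows that $\overline{\mathsf N}$ induces an isomorphism $\overline Q/\overline{Q^\beta}\to\overline{Q^\alpha}$. With (10), we obtain as Hecke modules
$$\ker\overline{\mathsf N}=\overline{Q^\beta}=\overline{Q^\alpha}\cong S.$$
By (Q4), $(\ker\overline{\mathsf N})[\mathfrak m]$ has dimension one.

On the other hand, $\overline Q[\mathfrak m]$ is a nonzero module over $\operatorname{End}(\rho_f^\tau)\otimes C=M_2(C)$. So it has dimension at least two. On it, $\Theta_\tau$ acts through the Sen operator of $\rho_f$ at $\tau$. That operator is semisimple by hypothesis, and its eigenvalues are equal because $k_\tau=1$. Therefore $\overline{\mathsf N}$ kills $\overline Q[\mathfrak m]$. This is a contradiction.

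**Step 4.** So there is a nonzero $g\in S$ with $\partial g=0$. By Proposition 5.1(2), $U_pg\ne0$ is $\tau$-classical. The $\tau$-classical forms in $S$ thus form a nonzero Hecke submodule. It contains the socle $S[\mathfrak m]=Cf$. ∎

### Proof of Theorem A

Suppose first that we are not in the case $d=2$, $k=(1,1)$. Then $f$ is $\sigma$-classical for every $\sigma$, by (Q3)(2) if $k_\sigma\ge2$ and by Theorem B if $k_\sigma=1$. By (Q3)(1), $f$ is classical.

In the remaining case we show that the hypotheses cannot hold. Choose a totally real quadratic extension $F'/F$ in which every prime above $p$ splits. Let $S'_W$ be the family over $F'$ with weights pulled back from $W$. Take its tame level and slope bound large enough to contain the base changes of the classical eigenforms in $S_W$, shrinking $W$ if necessary.

The unramified Hecke operators and the $U_{\mathfrak p'}$ over $F'$ act on $S_W$ through base change. Consider an element of the $\mathcal O(W)$-algebra they generate that kills $S'_W$. It is nilpotent on a Zariski dense set of fibres of $S_W$, hence nilpotent on $S_W$. So the base change of the eigensystem of $f$ occurs in the fibre of $S'_W$ at $0$.

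We obtain an eigenform $f'$ of parallel weight one over the quartic field $F'$, with $\rho_{f'}=\rho_f|_{G_{F'}}$. It is classical by the case already proved. By Rogawski–Tunnell [RT], $\rho_{f'}$ has finite projective image. This contradicts strong irreducibility. ∎

### Proof of Corollary C

If $\rho_f$ were strongly irreducible, Theorem A and [RT] would show that it has finite projective image, a contradiction. So either it has finite projective image, or it is induced from a character $\psi$ of a quadratic extension.

In the second case, let $\psi^c$ be the conjugate character. Then $\psi/\psi^c$ has all Hodge–Tate weights zero, so it has finite image on the inertia groups above $p$. By class field theory it has finite order. Thus the projective image is again finite. ∎
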